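\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Weak type constants for cubes and nearby bodies]{A square-root lower bound for the cubic maximal function, and an almost linear one for bodies near the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weak type $(1,1)$ constant of the centered Hardy--Littlewood maximal operator over cubes in $\R^n$ is at least $\sqrt n/35$. The best previous lower bound, due to Iakovlev and Str\"omberg, was $cn^{1/4}$. We also construct symmetric convex bodies, arbitrarily close to the cube, for which the constant is at least $cn/(\log n)^{2+\delta}$. Hence the Stein--Str\"omberg bound $O(n\log n)$ for general symmetric convex bodies is sharp up to logarithmic factors.
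\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^n$ be a symmetric convex body: a compact convex set with nonempty interior and $K=-K$. Write $|\cdot|$ for Lebesgue measure. For a finite positive Borel measure $\mu$, put
\[
M_K\mu(x)=\sup_{r>0}\frac{\mu(x+rK)}{|rK|}.
\]
Let $\Theta(K)$ be the least constant such that
\begin{equation}\label{weak}
\lambda\,|\{M_K\mu\ge\lambda\}|\le \Theta(K)\,\mu(\R^n)
\end{equation}
for all $\mu$ and all $\lambda>0$. The constant is the same with the level sets $\{M_K\mu>\lambda\}$. By mollification, it is also the same if only $L^1$ functions are allowed. A point mass shows that $\Theta(K)\ge1$. We write $Q_n=[-\frac12,\frac12]^n$ and $\Theta_n=\Theta(Q_n)$. Logarithms are natural.

\subsection*{Previous results}
Stein and Str\"omberg \cite{SS} proved that $\Theta(K)\le Cn\log n$ for all $n\ge 2$ and all $K$. This is the best known upper bound, even for cubes. Aldaz \cite{Al} proved that $\Theta_n\to\infty$. Aubrun \cite{Au} obtained $\Theta_n\ge c_\e(\log n)^{1-\e}$, and Iakovlev and Str\"omberg \cite{IS} improved this to
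\[
\Theta_n\ge c\,n^{1/4}.
\]
To my knowledge this has remained the best lower bound, both for $\Theta_n$ and for $\sup_K\Theta(K)$; see \cite[Section 9]{DGM} and the recent account in \cite[Section 2]{W}.

Naor and Tao \cite{NT} extended the $n\log n$ bound to Ahlfors--David $n$-regular metric measure spaces and showed that it is sharp in that class. Their examples are not normed spaces. For the Euclidean ball, the upper bound $O(n)$ of \cite{SS} has been improved in recent preprints to $O(\sqrt n\log n)$ \cite{SpSt} and then to $O(\log\log n)$ \cite{W}.

\subsection*{New results}

\begin{thm}\label{cube}
For every $n\ge1$,
\[
\Theta_n\ge\frac{\sqrt n}{35}.
\]
\end{thm}

\begin{thm}\label{near}
Let $0<\e\le\frac12$ and $\delta>0$. There is $c=c(\e,\delta)>0$ such that for every $n\ge2$ there is a convex body $K_n\subset\R^n$, invariant under all sign changes of the coordinates, with
\[
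(1-\e)Q_n\subset K_n\subset(1+\e)Q_n
\qquad\text{and}\qquad
\Theta(K_n)\ge \frac{c\,n}{(\log n)^{2+\delta}} .
\]
\end{thm}

Together with \cite{SS}, Theorem \ref{near} determines the growth exponent over all $n$-dimensional normed spaces:
\[
\sup_{K\subset\R^n}\Theta(K)=n^{1+o(1)}.
\]
For the cube itself, the order of growth remains open between $\sqrt n$ and $n\log n$.

\subsection*{The method}
The papers \cite{Al,Au,IS} test \eqref{weak} on a large piece of $\Z^n$. We take from them the use of lattices, the one-dimensional point count, and the truncation argument. The new step is to place a point mass in $k\asymp n$ of the coordinates. At a point whose last $k$ coordinates are $z$, we use the cube of side $2\|z\|_\infty$. Different side lengths then serve disjoint sets of points, so no overlaps have to be estimated.

The price is a factor $e^{-kt}$ in the average over a cube of side $e^t$. We cancel it with a rectangular lattice in the other coordinates. Its spacings are chosen so that the averages carrying most of the mass grow like $e^{kt}$ on a whole interval of values of $t$. The resulting lower bound is of order $k$ divided by the fluctuation of the logarithm of these averages. For the cube the fluctuation is $O(\sqrt n)$. For Theorem \ref{near} we deform the cube so that it becomes polylogarithmic.

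\section{A general lower bound}

A \emph{test pair} in $\R^d$ consists of a symmetric convex body $K$ and a random locally finite positive measure $\mu$ whose law is translation invariant and which satisfies $\E\mu(A)=|A|$ for all Borel sets $A$. We use only randomly translated lattices, Poisson processes, Lebesgue measure, and independent products of these. Put
\[
F_t=\frac{\mu(e^tK)}{|e^tK|},\qquad t\in\R .
\]
Since $\E F_t=1$, the formula
\begin{equation}\label{bias}
\E\,\varphi(G_t)=\E\big[F_t\,\varphi(\log F_t);\ F_t>0\big]
\qquad(\varphi\ge0\text{ Borel})
\end{equation}
defines the law of a real random variable $G_t$. It is the logarithm of the size-biased version of $F_t$.

If $(K_1,\mu_1)$ and $(K_2,\mu_2)$ are independent test pairs, then $(K_1\times K_2,\mu_1\otimes\mu_2)$ is a test pair, and its variable $F_t$ is the product of those of the factors. By \eqref{bias}, its variable $G_t$ is distributed as the \emph{independent sum} of those of the factors.

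\begin{lem}\label{main}
Let $(K,\mu)$ be a test pair, $k\ge1$ an integer, $I$ a compact interval of positive length, and $\ell\in\R$. For $j=1,2$ put
\[
D_j=\frac1{|I|}\int_I\E\,|G_t-kt-\ell|^j\,dt .
\]
Then
\[
\Theta(K\times Q_k)\ge\frac{k|I|}{4(1+D_1)}
\qquad\text{and}\qquad
\Theta(K\times Q_k)\ge\frac{k|I|}{\sqrt{12(1+D_2)}} .
\]
\end{lem}

\begin{proof}
Write $\Theta=\Theta(K\times Q_k)$. Choose $R_0$ with $e^tK\subset R_0Q_d$ for all $t\in I$. For $R>R_0$, let $\nu_R=(\mu|_{RQ_d})\otimes\delta_0$, a finite measure on $\R^d\times\R^k$ with expected mass $R^d$.

Suppose that $x\in(R-R_0)Q_d$ and $2\|z\|_\infty=e^t$ with $t\in I$. Then $0\in z+e^tQ_k$ and $x+e^tK\subset RQ_d$, so
\[
M_{K\times Q_k}\nu_R(x,z)\ge e^{-kt}\,\frac{\mu(x+e^tK)}{|e^tK|}.
\]
The right side has the law of $e^{-kt}F_t$. Also $|\{z:2\|z\|_\infty\le e^t\}|=e^{kt}$. Apply \eqref{weak} to $\nu_R$ with $\lambda=e^y$ and take expectations. By Fubini's theorem,
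\[
e^y(R-R_0)^d\int_I ke^{kt}\,\P(F_t\ge e^{y+kt})\,dt\le\Theta R^d .
\]
Letting $R\to\infty$ gives
\begin{equation}\label{dens}
\frac1{|I|}\int_I e^{y+kt}\,\P(F_t\ge e^{y+kt})\,dt\le \beta:=\frac{\Theta}{k|I|}
\qquad\text{for all }y\in\R .
\end{equation}

Let $\xi$ be an independent exponential variable of mean $1$. By \eqref{bias}, the density of $G_t-kt-\xi$ at $y$ is
\[
\E\big[e^{y+kt-G_t};\ G_t\ge y+kt\big]=e^{y+kt}\,\P(F_t\ge e^{y+kt}).
\]
Let $Z$ have the average of these laws over $t\in I$. Then \eqref{dens} says that the density of $Z$ is at most $\beta$. Hence $\P(|Z-a|>s)\ge1-2\beta s$ for all $a\in\R$ and $s>0$. Integrating over $0<s<1/(2\beta)$ gives
\[
\E|Z-a|\ge\frac1{4\beta},\qquad \E(Z-a)^2\ge\frac1{12\beta^2}.
\]
On the other hand, $\xi$ has mean $1$ and variance $1$, so
\[
\E|Z-\ell|\le D_1+1,\qquad \E(Z-\ell+1)^2=D_2+1.
\]
Both assertions follow.
\end{proof}

\section{Cubes: proof of Theorem \ref{cube}}

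Since $\Theta_n\ge1$, we may assume $n\ge35^2$. Set
\[
k=\lfloor n/5\rfloor,\qquad m=n-k,\qquad I=[0,\tfrac1{10}],\qquad
a_i=\max\Big(1,\frac{4^{i/n}}{e}\Big)\quad(i\ge1).
\]
For $1\le i\le m$, let $\mu_i$ put mass $a_i$ at each point of a uniformly random translate of $a_i\Z$, the translates being independent. We apply Lemma \ref{main} to $(Q_m,\mu_1\otimes\dots\otimes\mu_m)$.

\subsection*{The law of $G_t$}
Fix $t\in I$, so that $e^t<2a_i$ for all $i$. Let $N_i$ be the number of atoms of $\mu_i$ in $e^tQ_1$. The $i$th factor of $F_t$ is $a_ie^{-t}N_i$.

If $e^t\le a_i$, then $N_i\in\{0,1\}$ almost surely, and its size-biased version equals $1$. If $e^t>a_i$, then $N_i\in\{1,2\}$ and $\P(N_i=2)=e^t/a_i-1$. Its size-biased version then equals $2$ with probability
\[
2a_ie^{-t}(e^t/a_i-1)=2(1-a_ie^{-t}).
\]
With $\ell=\sum_{i\le m}\log a_i$, we therefore have, in distribution,
\begin{equation}\label{lawG}
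G_t-kt-\ell=T_t\log2-nt,
\end{equation}
where $T_t$ is a sum of independent Bernoulli variables with parameters $2(1-a_ie^{-t})_+$, $1\le i\le m$.

\subsection*{The mean}
Put
\[
w_i=-1+\frac{i\log4}{n},\qquad g(w)=\big(1-e^{\max(w,0)-t}\big)_+ ,
\]
so that $(1-a_ie^{-t})_+=g(w_i)$. If $i>m$, then $w_i>\frac45\log4-1>\frac1{10}$ and $g(w_i)=0$. Thus
\[
(\log2)\,\E T_t=(\log4)\sum_{i\ge1}g(w_i).
\]
The function $g$ is nonincreasing, $g(-1)=1-e^{-t}\le t$, and
\[
\int_{-1}^\infty g(w)\,dw=(1-e^{-t})+\int_0^t(1-e^{w-t})\,dw=t .
\]
This identity is the reason for the choice of the $a_i$. Comparing the integral with its right Riemann sum of step $(\log4)/n$ gives
\begin{equation}\label{mean}
nt-t\log4\le(\log2)\,\E T_t\le nt .
\end{equation}

\subsection*{Conclusion}
Since $\operatorname{Var}T_t\le\E T_t$, formulas \eqref{lawG} and \eqref{mean} give
\[
\E(G_t-kt-\ell)^2\le(\log2)^2\,\E T_t+(t\log4)^2\le nt\log2+0.02 .
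\]
Averaging over $I$, we get $D_2\le0.035\,n+0.02$. For $n\ge35^2$ we have $k\ge0.199\,n$ and
\[
12(1+D_2)\le0.42\,n+13\le\tfrac49\,n.
\]
Lemma \ref{main} now yields
\[
\Theta_n=\Theta(Q_m\times Q_k)\ge\frac{0.0199\,n}{\frac23\sqrt n}>\frac{\sqrt n}{35}.
\]
This proves Theorem \ref{cube}. \qed

\section{A body with a nearly deterministic lattice point count}

Fix $0<\e\le\frac12$ and $\delta>0$. From now on, all constants, including those implied by $O(\cdot)$, depend only on $\e$ and $\delta$. The constants $c,C>0$ may change from line to line.

\begin{prop}\label{core}
There are a compact interval $I$ of positive length and constants $c_0,A,C>0$ with the following property. For every sufficiently large $m$ there are a convex body $B\subset\R^m$, invariant under sign changes of the coordinates, and a function $H\in C^2(I)$ such that:
\begin{enumerate}
\item[(i)] $(1-\e)Q_m\subset B\subset(1+\e)Q_m$;
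\item[(ii)] $c_0m\le H'\le Am$ and $c_0m\le-H''\le Am$ on $I$;
\item[(iii)] for the test pair formed by $B$ and the counting measure on a uniformly random translate of $\Z^m$,
\[
\E|G_t-H(t)|\le C(\log m)^{2+\delta}\qquad(t\in I).
\]
\end{enumerate}
\end{prop}

The plan is to start from a smooth product density in place of $\one_B/|B|$. For such a density, the analogue of $G_t$ is a sum $\Phi_u(t)$ of functions of the separate coordinates $u_i$. We then define $B$ by a convex inequality that penalizes the deviation of $\Phi_u$ from a fixed function $H$.

\begin{proof}
\emph{Step 1: a one-dimensional density.}
We use the classical infinite convolution construction of smooth cutoffs \cite[Section 1.3]{Ho}. Let $Y_0,Y_1,\dots$ be independent and uniform on $Q_1$. For $j\ge1$, let $\e_j$ be proportional to $j^{-1-\delta}$, with $\sum_{j\ge1}\e_j=\e$. Let $p_0$ be the density of $Y_0+\sum_{j\ge1}\e_jY_j$, that is,
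\[
p_0(u)=\P\Big(\Big|u-\sum_{j\ge1}\e_jY_j\Big|\le\tfrac12\Big).
\]
Then $p_0$ is even, $0\le p_0\le1$, and $p_0$ vanishes outside $(1+\e)Q_1$. Also $p_0=1$ on $(1-\e)Q_1$ and $p_0\ge\frac12$ on $Q_1$. It is log-concave, as a limit of convolutions of log-concave densities \cite{Pr}. The derivative of the density of $\e_iY_i$ is a measure of total variation $2/\e_i$. Hence $p_0$ is smooth and
\begin{equation}\label{gev}
\|p_0^{(j)}\|_\infty\le\prod_{i=1}^j\frac2{\e_i}\le C^j(j!)^{1+\delta}.
\end{equation}

For $0\le\eta\le1$, put
\[
\psi(u)=-\log p_0(u)+\eta u^2\in[0,\infty],\qquad p=\alpha e^{-\psi},
\]
where $\alpha$ makes $p$ a probability density. If $Y$ has density $p$, then $e^tY$ modulo $1$ has density
\[
q_t(x)=e^{-t}\sum_{v\in\Z}p\big(e^{-t}(x+v)\big).
\]
For $0\le t\le\log2$ and $|u|\le1$, define
\begin{equation}\label{phi}
\phi(t,u)=\log q_t(e^tu)=\log\Big(e^{-t}\sum_{|v|\le4}p(u+e^{-t}v)\Big);
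\end{equation}
the terms with $|v|>4$ vanish. At least one of the points $u+e^{-t}v$ lies in $Q_1$, so the argument of the logarithm is bounded below by a positive constant. Thus $\phi$ is jointly smooth in $(\eta,t,u)$. It is even in $u$. Set
\[
h(t)=\int\phi(t,u)\,p(u)\,du=\int_0^1q_t(x)\log q_t(x)\,dx .
\]
By Jensen's inequality $h(t)\ge0$, with equality exactly when $q_t\equiv1$.

Take first $\eta=0$. Both $Y_0$ and $2Y_0$ are uniform modulo $1$, so $h(0)=h(\log2)=0$. When $e^t=\frac32$, the first Fourier coefficient of $q_t$ is
\[
\frac{\sin(3\pi/2)}{3\pi/2}\prod_{j\ge1}\frac{\sin(3\pi\e_j/2)}{3\pi\e_j/2}\ne0,
\]
so $h(\log\frac32)>0$. Therefore $h'$ is positive at some point and negative at a later one. Apply the mean value theorem to $h'$ between the former point and the next zero of $h'$. This gives a point of $(0,\log2)$ at which $h'>0$ and $h''<0$.

These two inequalities persist for nearby $t$ and small $\eta$. Moreover, as $\eta\to0$,
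\[
\bar\psi:=\int_{\{p>0\}}\psi\,p\ \longrightarrow\ -\int p_0\log p_0\in(0,\infty).
\]
We can therefore fix $\eta>0$, $c_0>0$ and a compact interval $I\subset(0,\log2)$ of positive length such that
\begin{equation}\label{choice}
\bar\psi\ge4\eta,\qquad h'\ge2c_0\ \text{ and }\ h''\le-2c_0\ \text{ on } I .
\end{equation}
Let $A\ge1$ bound the absolute values of $\phi$ and of its partial derivatives of order at most $3$ on $I\times[-1,1]$.

\medskip
\emph{Step 2: higher derivatives.}
Let $L=\lceil\log m\rceil$. We claim that there is a constant $C_0$ such that
\begin{equation}\label{der}
\frac{|\partial_t^j\phi(t,u)|}{j!}\le C_0\,(C_0L^\delta)^j
\qquad(0\le j\le L,\ t\in I,\ |u|\le1).
\end{equation}
By \eqref{gev} and Leibniz's rule, $\|p^{(j)}\|_\infty/j!\le C(CL^\delta)^j$ for $j\le L$. Fix $(t,u)$, and let $P_v$ be the Taylor polynomial of degree $L$ of $p$ at $u+e^{-t}v$. The entire function
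\[
\gamma(\zeta)=e^{-t-\zeta}\sum_{|v|\le4}P_v(u+e^{-t-\zeta}v)
\]
has the same derivatives of order at most $L$ at $\zeta=0$ as $e^{\phi(t+\zeta,u)}$. Summing a geometric series gives $|\gamma(\zeta)-\gamma(0)|\le CL^\delta|\zeta|$ when $L^\delta|\zeta|$ is small enough. Since $e^{-A}\le\gamma(0)\le e^A$, the function $\log\gamma$ is holomorphic and bounded by a constant on a disc of radius $cL^{-\delta}$. Cauchy's estimates give \eqref{der}.

\medskip
\emph{Step 3: the choice of $H$.}
For $u\in[-1,1]^m$ and $t\in I$, put
\[
\Phi_u(t)=\sum_{i=1}^m\phi(t,u_i),\qquad\Psi(u)=\sum_{i=1}^m\psi(u_i).
\]
The product density is $p^{\otimes m}=\alpha^me^{-\Psi}$. Let $\Omega$ be the set of $u\in[-1,1]^m$ such that
\[
|\Psi(u)-m\bar\psi|\le\eta m,\qquad
\sup_I|\Phi_u'-mh'|\le c_0m,\qquad
\sup_I|\Phi_u''-mh''|\le c_0m .
\]
The functions $\Phi_u'/m$, $\Phi_u''/m$, $h'$ and $h''$ are $A$-Lipschitz. Apply the weak law of large numbers to $\Psi$, and to $\Phi'_u$ and $\Phi''_u$ at the points of a fixed finite net in $I$. It shows that $\int_\Omega p^{\otimes m}\ge\frac12$ for large $m$.

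Divide $I$ into $O(L^\delta)$ intervals of equal length $\rho\le(eC_0L^\delta)^{-1}$. By \eqref{der},
\[
\frac{\rho^j\,|\Phi_u^{(j)}(t)|}{j!}\le C_0m\,e^{-j}\qquad(0\le j\le L,\ t\in I).
\]
On each of these intervals, $\Phi_u$ therefore differs by at most $C_0me^{-L}\le C_0$ from its Taylor polynomial of degree $L-1$ at the left endpoint $s$.

Partition $\Omega$ according to the value of $\lfloor\Psi(u)\rfloor$ and the values of all the integers
\[
\Big\lfloor L\,\frac{\rho^j\,\Phi_u^{(j)}(s)}{j!}\Big\rfloor,
\qquad 0\le j<L,\quad s\text{ a left endpoint}.
\]
There are $O(L^{1+\delta})$ such integers, and each takes $O(mL)$ values. The integer $\lfloor\Psi(u)\rfloor$ takes $O(m)$ values on $\Omega$. The number of classes is thus at most $\exp(CL^{2+\delta})$, and some class $S$ satisfies
\begin{equation}\label{class}
\int_Sp^{\otimes m}\ge\exp(-CL^{2+\delta}).
\end{equation}

Choose $u^0\in S$ and define
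\[
H=\Phi_{u^0},\qquad W(u)=\sup_{t\in I}|\Phi_u(t)-H(t)|\quad(u\in[-1,1]^m).
\]
Property (ii) follows from $u^0\in\Omega$, from \eqref{choice}, and from the choice of $A$. With $C_1=2C_0+1$, the definition of the classes gives
\begin{equation}\label{onS}
W(u)\le C_1\quad\text{and}\quad|\Psi(u)-\Psi(u^0)|\le1\qquad(u\in S).
\end{equation}

\medskip
\emph{Step 4: the body.}
Put $\kappa=\eta/A$ and $b=\Psi(u^0)+1+\kappa C_1$, and define
\[
B=\{u\in[-1,1]^m:\ \Psi(u)+\kappa W(u)\le b\}.
\]
We have
\[
\Psi(u)+\kappa W(u)=\sup_{t\in I,\ \sigma=\pm1}
\Big(\sum_{i=1}^m\big[\psi(u_i)+\sigma\kappa\,\phi(t,u_i)\big]-\sigma\kappa H(t)\Big).
\]
Each function in square brackets is even, lower semicontinuous and convex. Indeed, $-\log p_0$ is convex, and $\eta u^2+\sigma\kappa\phi(t,u)$ has second derivative in $u$ at least $2\eta-\kappa A>0$. Hence $B$ is compact, convex and invariant under sign changes.

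Outside $(1+\e)Q_m$ we have $\Psi=\infty$. On $(1-\e)Q_m$ we have $\Psi\le\eta m/4$ and $W\le2Am$, so there
\[
\Psi+\kappa W\le3\eta m\le m(\bar\psi-\eta)\le\Psi(u^0)\le b .
\]
This proves (i).

By \eqref{onS}, $S\subset B$, and $\Psi\ge b-2-\kappa C_1$ on $S$. Hence \eqref{class} gives
\[
|B|\,\alpha^me^{-b}\ge e^{-D}\qquad\text{with }D=CL^{2+\delta}.
\]
On $B$ we have $e^{-b}\le e^{-\Psi-\kappa W}$. We obtain the pointwise bound
\begin{equation}\label{dom}
\frac{e^{\kappa W(u)}}{|B|}\le e^{D}\,p^{\otimes m}(u)\qquad(u\in B).
\end{equation}
Let $U$ be uniform on $B$. Integrating \eqref{dom} over $B$ gives $\E e^{\kappa W(U)}\le e^D$. By Jensen's inequality,
\begin{equation}\label{EW}
\E W(U)\le D/\kappa .
\end{equation}

\medskip
\emph{Step 5: the lattice count.}
Fix $t\in I$, and let $X$ be $e^tU$ modulo $\Z^m$. Its density on the torus is
\[
f_t(x)=\frac{\#\big((x+\Z^m)\cap e^tB\big)}{|e^tB|}.
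\]
For the test pair in (iii), $F_t$ is the value of $f_t$ at a uniform point of the torus. By \eqref{bias}, $G_t$ has the law of $\log f_t(X)$.

Since $W\ge0$, \eqref{dom} gives $\one_B/|B|\le e^Dp^{\otimes m}$. Dilating and periodizing, we get $f_t\le e^Dq_t^{\otimes m}$. The ratio $R=f_t(X)/q_t^{\otimes m}(X)$ therefore satisfies $0<R\le e^D$ almost surely, and
\[
\E R^{-1}=\int_{\{f_t>0\}}q_t^{\otimes m}\le1 .
\]
As $|\log R|\le D+R^{-1}$, it follows that $\E|\log R|\le D+1$. By \eqref{phi}, $\log q_t^{\otimes m}(X)=\Phi_U(t)$. Using \eqref{EW}, we conclude that
\[
\E|G_t-H(t)|\le\E|\log R|+\E W(U)\le D+1+D/\kappa .
\]
This proves (iii).
\end{proof}

\section{Proof of Theorem \ref{near}}

Lemma \ref{main} requires $G_t$ to stay near an affine function, whereas $H$ is strictly concave. We correct this with additional cube factors carrying Poisson processes.

\begin{lem}\label{poisson}
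For every integer $d\ge1$ and every $s\in\R$, there is a test pair $(Q_d,\mu)$ such that
\[
\E\,|G_t-d\,(s-t)_+|\le e^{-d|t-s|/2}\qquad(t\in\R).
\]
\end{lem}

\begin{proof}
Let $\mu$ put mass $e^{ds}$ at each point of a Poisson process of intensity $e^{-ds}$ in $\R^d$. Then $F_t=N/\lambda$, where $N$ is a Poisson variable of mean $\lambda=e^{d(t-s)}$. The size-biased version of $N$ is $N+1$. So $G_t$ has the law of $\log V$, where $V=(N+1)/\lambda$.

If $t\le s$, then $\lambda\le1$ and
\[
\E|G_t-d(s-t)|=\E\log(N+1)\le\lambda\le\lambda^{1/2}.
\]
If $t>s$, use $(\log V)^2\le V+V^{-1}-2$ together with $\E V=1+1/\lambda$ and $\E V^{-1}=1-e^{-\lambda}$. These give $\E G_t^2\le1/\lambda$, and so $\E|G_t|\le\lambda^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{near}]
It suffices to treat large $n$: for the remaining $n$, take $K_n=Q_n$ and decrease $c$. Let $I,c_0,A$ be as in Proposition \ref{core}. Put $m=\lfloor n/(1+A)\rfloor$, and take the corresponding $B$ and $H$.

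Divide $I$ into $J=\lceil\sqrt m\,\rceil$ intervals of length $\Delta=|I|/J$, with endpoints $t_0<\dots<t_J$. Define the integers
\[
k_j=\Big\lfloor\frac{H(t_j)-H(t_{j-1})}{\Delta}\Big\rfloor\quad(1\le j\le J),\qquad
d_j=k_j-k_{j+1}\quad(1\le j<J),\qquad k=k_J .
\]
By (ii), $d_j\ge c_0m\Delta-1$. For large $m$ we therefore have
\begin{equation}\label{sizes}
d_j\Delta\ge c,\qquad k\ge\frac{c_0m}{2},\qquad k+\sum_{j<J}d_j=k_1\le Am .
\end{equation}

The function
\[
\widetilde H(t)=kt-\sum_{j=1}^{J-1}d_j(t_j-t)_+
\]
has slope $k_j$ on $(t_{j-1},t_j)$. This is within $1$ of the slope of the piecewise linear interpolant of $H$ at the points $t_j$. The interpolant is within $Am\Delta^2\le C$ of $H$. Hence, for some $\ell\in\R$,
\begin{equation}\label{approx}
|H(t)-\widetilde H(t)-\ell|\le C\qquad(t\in I).
\end{equation}

Now take the independent product of the following test pairs:
\begin{itemize}
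\item the pair in $\R^m$ from Proposition \ref{core};
\item for each $1\le j<J$, the pair in $\R^{d_j}$ from Lemma \ref{poisson}, with $s=t_j$;
\item if $n>m+k_1$, the cube $Q_{n-m-k_1}$ with Lebesgue measure, for which $G_t=0$.
\end{itemize}
By \eqref{sizes}, $m+k_1\le n$, and the product is a test pair in $\R^{n-k}$ with body $B\times Q_{n-m-k}$. Its variable $G_t$ is the sum of those of the factors. Proposition \ref{core}(iii), Lemma \ref{poisson} and \eqref{approx} give, for $t\in I$,
\[
\E|G_t-kt-\ell|\le C(\log m)^{2+\delta}+\sum_{j=1}^{J-1}e^{-d_j|t-t_j|/2}+C .
\]
The points $t_j$ are spaced $\Delta$ apart and $d_j\ge c/\Delta$, so the sum over $j$ is bounded by a constant. Thus $D_1\le C(\log n)^{2+\delta}$ in Lemma \ref{main}.

Put $K_n=B\times Q_{n-m}$. This body is invariant under sign changes, and by (i) it lies between $(1-\e)Q_n$ and $(1+\e)Q_n$. Lemma \ref{main} and \eqref{sizes} give
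\[
\Theta(K_n)\ge\frac{k|I|}{4(1+D_1)}\ge\frac{c\,n}{(\log n)^{2+\delta}}.\qedhere
\]
\end{proof}

\end{document}
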